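\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{mathptmx}
\usepackage[margin=1.1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Exponential chaos in temperature and external field\\ in the Edwards--Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Gaussian Edwards--Anderson model on $\Z^d$, $d\geq2$, in a Gaussian random field, at two different points of the temperature--field plane. We prove that the site overlap and the bond overlap of the two systems are close to explicit constants, up to a probability exponentially small in the volume. Consequently, they take these values for every pair of infinite-volume Gibbs measures. In zero field we bound the overlap length by $|\beta_1-\beta_2|^{-2-o(1)}$. The proof replaces the Gaussian disorder by one that contains vacant sites, and moves the vacancies through the lattice to turn the change of parameters into a change of disorder.
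\end{abstract}

\section{Introduction}

Fisher and Huse \cite{FH} and Bray and Moore \cite{BM} predicted that any change of temperature, however small, rebuilds the equilibrium state of a spin glass at large distances. Beyond a scale called the overlap length, the old and the new state should share only what the disorder imposes locally, so that their overlap is a constant. The prediction was made for short-range models, but the published proofs of chaos in temperature concern mean-field models. In this paper we prove it for the nearest-neighbour model of Edwards and Anderson \cite{EA}, with or without external field and at the level of large deviations. The same proof gives chaos in the external field.

Let $d\geq2$, $\Lambda=[-n,n]^d\cap\Z^d$ and $N=|\Lambda|$. By an \emph{edge} we mean either a \emph{bond}, that is, a pair of neighbouring sites, or a single site. Let $J=(J_e)$ be independent standard Gaussian couplings indexed by the edges of $\Z^d$, let $\EE$ be the set of edges contained in $\Lambda$, and write $\sigma_e=\prod_{x\in e}\sigma_x$. Given $\beta_j>0$ and $h_j\geq0$ for $j=1,2$, the Gibbs measure of the $j$th system on $\{-1,+1\}^\Lambda$ is
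\begin{equation}
G^j(\sigma)=\frac1{Z^j}\exp\beta_j\Bigl(\sum_{\text{bonds }e\in\EE}J_e\sigma_e+h_j\sum_{x\in\Lambda}J_x\sigma_x\Bigr).
\label{Gibbs}
\end{equation}
We write $\la\,\cdot\,\ra$ for the average over a sample $(\sigma,\rho)$ from $G^1\times G^2$. The site overlap and the bond overlap are
$$
R=\frac1N\sum_{x\in\Lambda}\sigma_x\rho_x,\qquad
Q=\frac1{dN}\sum_{\text{bonds }e\in\EE}\sigma_e\rho_e .
$$

\begin{theorem}\label{Th1}
If $(\beta_1,h_1)\neq(\beta_2,h_2)$ then there are constants $\chi,\chi'$ with the following property. For each $q>0$ there is $c>0$ such that, for all large $n$,
\begin{equation}
\e\bigl\la I\bigl(|R-\chi|+|Q-\chi'|\geq q\bigr)\bigr\ra\leq e^{-cN}.
\label{main}
\end{equation}
If $h_1=0$ or $h_2=0$ then $\chi=0$.
\end{theorem}

The constants are given in (\ref{chis}). They are the overlaps of the local magnetizations that remain after the distant disorder has been averaged out. Since boundary conditions change the energy only by a surface term, (\ref{main}) also controls boundary conditions that depend on the disorder.

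\begin{theorem}\label{Th2}
Let $(\beta_1,h_1)\neq(\beta_2,h_2)$. For almost every $J$, and for all infinite-volume Gibbs measures $\Gamma^1$ and $\Gamma^2$ of the two systems, $R\to\chi$ and $Q\to\chi'$ as $n\to\infty$, almost surely under $\Gamma^1\times\Gamma^2$.
\end{theorem}

When one of the fields vanishes, we can let the two temperatures approach each other.

\begin{theorem}\label{Th3}
Let $h_1=0$, and fix $h_2\geq0$, $q,\alpha>0$ and a compact interval in $(0,\infty)$. There is $c>0$ such that, for all $\beta_1,\beta_2$ in this interval and all $n$,
$$
\e\bigl\la I(|R|\geq q)\bigr\ra\leq4\exp\bigl(-c|\beta_1-\beta_2|^{2d+\alpha}N\bigr).
$$
\end{theorem}

The scaling theory of \cite{BM,FH} puts the overlap length at $|\beta_1-\beta_2|^{-1/\zeta}$, where $\zeta$ is the chaos exponent. In these terms, Theorem \ref{Th3} says that $\zeta\geq1/2$.

For mixed even $p$-spin models, Chen and Panchenko \cite{CP} and Chen \cite{Chen} obtained chaos under special changes of the parameters. Panchenko \cite{Pan} proved for generic models that the overlap at two temperatures converges to a constant, and his theorem is the model for Theorem \ref{Th1}. Aronow and Lopatto \cite{AL} recently treated the Sherrington--Kirkpatrick model in zero field. The last two proofs rest on the Parisi formula, which has no counterpart on $\Z^d$. For the Edwards--Anderson model, the closest results concern chaos in disorder. Chatterjee \cite{ChEA} proved that, in zero field, a small perturbation of the couplings makes the site overlap of the ground states vanish. Chen, Kim and Sen \cite{CKS} extended this to positive temperatures and to other graphs. Their method uses the spin-flip symmetry, and does not apply in a field or to the bond overlap, which does not tend to zero \cite{ChBook}.

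We neither assume nor prove that the model has a spin glass phase, and our results hold whatever the number of pure states. We do not treat zero temperature, uniform fields or $\pm1$ couplings.

The proof has two parts. In Sections \ref{SecLocal} and \ref{SecDisorder} we establish an exponential form of chaos in disorder that covers external fields and the bond overlap. It comes from the log-concavity of the law of the edge energies. In Sections \ref{SecReplace}--\ref{SecCompare} we show that a change of parameters decorrelates the systems at least as much as some change of disorder. The mechanism is easiest to see at a site with only two nonzero couplings. Summing over its spin leaves one effective coupling in each system, and these are two different functions of the same two variables. One of them can therefore be varied while the other stays fixed. By alternating such variations we move a vacant site through the lattice, and at each step one of the systems notices nothing. Two observables that are strongly correlated, one from each system, must then be insensitive to the couplings at any site that the vacancy can reach.

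The Gaussian model has no vacancies, and the moves also need infinite effective couplings. However, Gibbs averages are analytic in each coupling. For a large parameter $M$, this allows us to insert such configurations with probability $e^{-CM^2}$ at the price of an error $e^{-M^3}$ per site. The error is smaller than every power of the noise that we gain, and this is why the two parts fit together.

Throughout, distances are in the sup norm. The constants $C,c>0$ may change from line to line. Unless stated otherwise, they depend only on $d,h_1,h_2$ and a compact interval containing $\beta_1,\beta_2$. The integer $M$ is always taken large enough, depending also on the parameters $\delta,a,r_0$ introduced below, and
\begin{equation}
\ell=M^{25},\qquad p=\ell^{-d}/M,\qquad \eta=e^{-M^3}.
\label{params}
\end{equation}
The standard Gaussian law is $\gamma$, and $\gamma_M$ is $\gamma$ conditioned on $[-M,M]$.

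\section{Local magnetizations}\label{SecLocal}

In this section and the next there is one system, so we drop the index $j$. We write the exponent in (\ref{Gibbs}) as $\sum_ec_eJ_e\sigma_e$, where $c_e=\beta$ for bonds and $c_e=\beta h$ for sites. The first lemma holds for any finite set in place of $\Lambda$. A variance bound of this type is classical for gauge-related boundary conditions \cite{NS}.

\begin{lemma}\label{LemCut}
Let $K\subseteq\EE$, let $Z_K$ be the partition function with the edges in $K$ removed, and let $D=\log Z-\log Z_K$. Then, for all real $s$,
$$
\e\exp s(D-\e D)\leq\exp\Bigl(\frac{s^2}2\sum_{e\in K}c_e^2\Bigr).
$$
\end{lemma}
\textbf{Proof.} Multiply the coefficients on $K$ by $\tau\in[0,1]$, and denote the resulting objects by $c_e(\tau)$, $Z_\tau$ and $\la\,\cdot\,\ra_\tau$. Then $D=\int_0^1\la V\ra_\tau\,d\tau$ with $V=\sum_{e\in K}c_eJ_e\sigma_e$. For fixed $\sigma$, the gauge transformation $J_e\mapsto J_e\sigma_e$ preserves the Gaussian measure and the function $Z_\tau$. Hence, under $\e\la\,\cdot\,\ra_\tau$, the vector $y=(J_e\sigma_e)_{e\in\EE}$ has density proportional to
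$$
\exp\Bigl(-\frac{|y|^2}2+\sum_ec_e(\tau)y_e-\log Z_\tau(y)\Bigr).
$$
The function $\log Z_\tau$ is convex. The Brascamp--Lieb inequality \cite{BL} gives $\Var(v\cdot y)\leq|v|^2$ under any density $e^{-W}$ with $\nabla^2W\geq I$. It applies to our density and to its tilts by $e^{sV}$, so the second derivative of $s\mapsto\log\e\la e^{sV}\ra_\tau$ is at most $\sum_Kc_e^2$. Thus $V$ satisfies the stated bound under $\e\la\,\cdot\,\ra_\tau$. Jensen's inequality transfers it to $\la V\ra_\tau$ and then to $D$.
\qed

For a finite set $B$ and $e\subseteq B$, let $m_e^B$ be the Gibbs average of $\sigma_e$ in $B$ with free boundary conditions. Let $\partial_eB$ be the set of bonds leaving $B$. For a function $f$ of the couplings, $\|f\|$ is its $L^2$ norm and $f^{<k}$ is its projection on polynomials of degree less than $k$. As in \cite{ChBook}, a small variance forces the low-degree part of a gradient to be small.

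\begin{lemma}\label{LemLocal}
There is a translation covariant family of functions $m_e(J)\in[-1,1]$ such that, for every finite $B\subset\Z^d$ and $k\geq1$,
\begin{equation}
\sum_{e\subseteq B}c_e^2\,\bigl\|(m_e^B-m_e)^{<k}\bigr\|^2\leq\beta^2k\,|\partial_eB|.
\label{lowdeg}
\end{equation}
If $h=0$ then $m_x=0$ for all sites $x$.
\end{lemma}
\textbf{Proof.} Apply Lemma \ref{LemCut} in a box $B'\supseteq B$, removing the bonds between $B$ and $B'\setminus B$. For $e\subseteq B$ we have $\partial D/\partial J_e=c_e(m_e^{B'}-m_e^B)$. The Hermite expansion gives $\sum_e\|(\partial D/\partial J_e)^{<k}\|^2\leq k\,\Var D$, so (\ref{lowdeg}) holds with $m_e^{B'}$ in place of $m_e$. This inequality survives convex combinations and weak limits. Average $m_e^{B'}$ over $B'=y+[-2i,2i]^d$ with $y\in[-i,i]^d$, and take weak limits for all $e$ along a subsequence $i\to\infty$. The limit is translation covariant. The last claim is the spin-flip symmetry.
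\qed

With $m^1,m^2$ the families of the two systems and $e_1,\ldots,e_d$ the bonds from the origin in the positive directions, the constants in Theorem \ref{Th1} are
\begin{equation}
\chi=\e\, m_0^1m_0^2,\qquad \chi'=\frac1d\sum_{i\leq d}\e\, m_{e_i}^1m_{e_i}^2.
\label{chis}
\end{equation}
Let $\bar c\geq1$ be a constant that bounds the coefficients $c_e$ of both systems. We call a family $\varphi_e(J)\in[-1,1]$ \emph{simple} if, for some $r_0\geq0$ and $0<a\leq1/(64\bar c)$, each $\varphi_e$ is a function of the variables $J_fI(|J_f|>a)$ with $f$ within distance $r_0$ of $e$. By martingale convergence, for each $\delta>0$ there is a simple translation covariant family with $\|\varphi_e-m_e\|\leq\delta$ for all $e$.

\section{Chaos in disorder}\label{SecDisorder}

We start with the form of analyticity that will be used in the whole paper. Call a function $\psi$ on the real line \emph{regular} if
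$$
\psi(x)=\Bigl(\frac{\sum_ip_i'e^{\lambda_ix}}{\sum_ip_ie^{\lambda_ix}}\Bigr)^s,
$$
where the sums are finite and nonzero, $p_i,p_i'\geq0$, $|\lambda_i|\leq4\bar c$ and $0<s\leq1$. Clearly,
\begin{equation}
\psi(x+y)\leq e^{8\bar c|y|}\psi(x).
\label{harnack}
\end{equation}

\begin{lemma}\label{LemKernel}
There are functions $k_0,k_1$ on $[0,a]$ with $\int k_0=1$, $\int k_1=0$, $|k_0|\leq2M^8/a$ and $|k_1|\leq M^{17}$ such that every regular $\psi$ satisfies $|\psi''|\leq C\psi$ and
$$
\Bigl|\psi^{(i)}(x)-\int k_i(y)\psi(x+y)\,dy\Bigr|\leq e^{-M^4}\psi(x),\qquad i=0,1.
$$
The same is true with $[-a,0]$ in place of $[0,a]$.
\end{lemma}
\textbf{Proof.} For complex $|z|\leq1/(16\bar c)$, passing from $x$ to $x+z$ multiplies each of the two sums by a number within $e^{1/4}-1<0.3$ of $1$. So $\psi(x+z)$ is analytic in this disc and bounded by $2\psi(x)$. This bounds $\psi''$, and shows that the Taylor polynomial of degree $m=M^4$ has error at most $4^{-m}\psi(x)$ on $[-a,a]$. Let $P_i$ be the Legendre polynomials transported to $[0,a]$ or $[-a,0]$, so that $|P_i|\leq1$ and $|P_i'(0)|=i(i+1)/a$. The kernels
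$$
k_0=\sum_{i\leq m}\frac{2i+1}aP_i(0)P_i,\qquad k_1=\sum_{i\leq m}\frac{2i+1}aP_i'(0)P_i
$$
reproduce the value and the derivative at $0$ of polynomials of degree at most $m$. They are bounded by $(m+1)^2/a$ and $(m+1)^4/a^2$, and the claim follows.
\qed

We now describe the perturbation of the disorder that will come out of Section \ref{SecCompare}. Declare each site of $\Z^d$ \emph{frozen} with probability $p$, independently of everything else. Let $U$ be the set of $e\in\EE$ such that
\begin{itemize}
\item[(i)] no frozen site and no site outside $\Lambda$ is within distance $5\ell$ of $e$;
\item[(ii)] no edge $f$ with $|J_f|>M$ is within distance $2\ell$ of $e$.
\end{itemize}
Given $t\in(0,1/2]$, obtain $J'$ from $J$ by resampling each $J_e$, $e\in U$, from $\gamma_M$, independently with probability $t$. Let $\sigma$ and $\sigma'$ be conditionally independent samples from the Gibbs measures with couplings $J$ and $J'$. In this section $\e$ includes the average over $\sigma,\sigma'$.

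Let $\GG$ be generated by the frozen sites, the set $\{f:|J_f|>M\}$ and the couplings outside $U$. Given $\GG$, the couplings in $U$ are independent with law $\gamma_M$. In particular, $J'$ has the same law as $J$. Let $Pf=\e(f(J')\,|\,J,\GG)$. If $f=\sum_{S\subseteq U}f_S$ is the orthogonal Efron--Stein decomposition given $\GG$, then $Pf_S=(1-t)^{|S|}f_S$.

Let $\EE_0$ be either the set of all bonds in $\Lambda$ or the set of all sites in $\Lambda$. For a simple family $\varphi$, put
\begin{equation}
X_e=\sigma_e-\varphi_e(J),\qquad X_e'=\sigma_e'-\varphi_e(J').
\label{Xs}
\end{equation}

\begin{theorem}\label{ThField}
Suppose that $c_e>0$ on $\EE_0$, that $\|\varphi_e-m_e\|\leq\delta<1$ for all $e$, and that $t\geq e^{-M^3}$. Then there is $\lambda_1\geq(te^{-M^2})^C$ such that, for all large $n$,
\begin{equation}
\e\exp\lambda_1\sum_{e\in\EE_0}X_eX_e'\leq C\exp\bigl(C\delta^{1/2}\lambda_1N\bigr).
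\label{DC}
\end{equation}
\end{theorem}
\textbf{Proof.} Put $H=e^{M^2}/t$, $L=\lceil H^3\rceil$ and $\kappa=L^{-d-1}$. Cut $\Lambda$ into boxes along a grid of mesh $L$. Let $F=\log Z$, let $F_L$ be the same quantity without the at most $CN/L$ bonds between boxes, and let $D=F-F_L$. Write $\partial F_L/\partial J_e=c_em_e^L$, where $m_e^L=m_e^B$ if $e$ lies in a box $B$ and $m_e^L=0$ on the removed bonds.

\emph{Step 1.} We first show that
\begin{equation}
\e\sum_{e\in\EE_0\cap U}\bigl|P(m_e^L-\varphi_e)\bigr|\leq C\delta^{1/2}N.
\label{smooth}
\end{equation}
Let $T_\tau$ be the Ornstein--Uhlenbeck semigroup, and fix $\tau>0$ with $\|m_e-T_\tau m_e\|\leq\delta$ for all $e$. Let $\tilde F=F_L-e^\tau T_\tau F_L$, so that $\partial\tilde F/\partial J_e=c_eg_e$ with $g_e=m_e^L-T_\tau m_e^L$. Take $k=\lceil1/(t\delta^2)\rceil$. Since $k/L\to0$ as $M\to\infty$, summing (\ref{lowdeg}) over the boxes gives
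\begin{equation}
\sum_ec_e^2\|g_e^{<k}\|^2\leq C\delta^2N,\qquad
\sum_{e\in\EE_0}\|T_\tau m_e^L-\varphi_e\|\leq C\delta N.
\label{two}
\end{equation}
For the second bound we use (\ref{lowdeg}) with degree $\lceil\sqrt L\rceil$, and the fact that $T_\tau$ damps the higher degrees.

Let $T$ contain each edge of $\EE$ independently with probability $t$. Conditioning on more variables reduces the mean conditional variance, so
$$
\e\sum_{S\subseteq U}\bigl(1-(1-t)^{|S|}\bigr)\tilde F_S^2
=\e\Var\bigl(\tilde F\,|\,T,\GG,J_{U\setminus T}\bigr)\leq\e\Var\bigl(\tilde F\,|\,T,J_{T^c}\bigr).
$$
On the right, a Hermite component of degree $i$ has weight at most $\min(ti,1)$. The right side is therefore at most
$$
t\sum_ec_e^2\|g_e^{<k}\|^2+\frac1k\sum_ec_e^2\|g_e\|^2\leq Ct\delta^2N.
$$
Let $P^e$ be the operator $P$ acting only on $U\setminus\{e\}$, and let $\Var_e$ be the variance in $J_e$ under $\gamma_M$. Since $1-(1-t)^i\geq ti(1-t)^{2(i-1)}$, we obtain $\e\sum_{e\in U}\Var_e(P^e\tilde F)\leq C\delta^2N$. As a function of $J_e$, $f=P^e\tilde F$ has bounded first and second derivatives. Integration by parts gives
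$$
\int (f')^2\,d\gamma_M\leq C(\Var_ef)^{1/2}+CMe^{-M^2/2}.
$$
Here $f'=c_eP^eg_e$, and resampling $J_e$ is a contraction. Hence $\e\sum_{e\in\EE_0\cap U}(Pg_e)^2\leq C\delta N$. Together with the second bound in (\ref{two}), this proves (\ref{smooth}).

\emph{Step 2.} Let $b_e=X_e$ and $v_e=\kappa b_e/c_e$ on $\EE_0\cap U$, and let $b_e=v_e=0$ elsewhere. We claim that, for $0<s\leq1$,
\begin{equation}
\e\exp s\bigl(D(J'+v)-\e D\bigr)\leq\exp CN\bigl(s^2/L+H^2\kappa^2\bigr).
\label{shift}
\end{equation}
Condition on $J,\GG$ and $\sigma$. Then $v$ is fixed, and the $J_e'$, $e\in U$, are independent with laws $\pi_e=(1-t)\delta_{J_e}+t\gamma_M$. At each $x\in[-M,M]$, choose the kernel $k_1$ that points towards the origin, translate it to $x$, and average over $\pi_e(dx)$. The result is a signed measure $r_e\,d\pi_e$ with $|r_e|\leq H$ and $\int r_e\,d\pi_e=0$. Note that $e^{-M^4}\leq\kappa^2$ and $|v_e|H\leq1/2$. By Taylor's formula and Lemma \ref{LemKernel}, every regular $\psi$ satisfies
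$$
\int\psi(x+v_e)\,d\pi_e(x)\leq(1+C\kappa^2)\int\psi\,(1+v_er_e)\,d\pi_e.
$$
The function $e^{sD}$ is regular in each coupling. Applying the last inequality edge by edge, we bound the left side of (\ref{shift}) by
$$
e^{C\kappa^2N}\,\e\Bigl[e^{s(D(J')-\e D)}\prod_{e\in U}\bigl(1+v_er_e(J_e')\bigr)\Bigr].
$$
The product has second moment at most $e^{CH^2\kappa^2N}$. The Cauchy--Schwarz inequality and Lemma \ref{LemCut} give (\ref{shift}).

\emph{Step 3.} Each of the following inequalities fails with probability at most $2e^{-\kappa^2N}$:
\begin{align}
\kappa\sum_eb_e\sigma_e'&\leq F(J'+v)-F(J')+\delta\kappa N,\label{i1}\\
D(J'+v)-D(J')&\leq2\delta\kappa N,\label{i2}\\
\sum_eb_e(m_e^L-\varphi_e)(J')&\leq C\delta^{1/2}N,\label{i3}\\
|\EE\setminus U|&\leq\delta N.\label{i4}
\end{align}
Indeed, (\ref{i1}) is Markov's inequality for the Gibbs measure. For (\ref{i2}), use (\ref{shift}) for the upper tail of $D(J'+v)$ and Lemma \ref{LemCut} for the lower tail of $D(J')$, both with $s=c\delta\kappa L$, and recall that $L\geq H^3$.

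For the other two we use the bounded differences inequality. If a function of $CN/L^d$ independent variables changes by at most $CL^d$ with each of them, then it exceeds its mean by $\delta N/2$ with probability at most $\exp(-c\delta^2N/L^d)$. Our variables are the data in the cubes of the grid. Given $J,\GG,\sigma$, the sum in (\ref{i3}) is such a function of $J'$, and its mean is at most twice the sum in (\ref{smooth}). That sum, and also $|\EE\setminus U|$, are such functions of $J$ and the frozen sites. Finally, $\e|\EE\setminus U|\leq CN(1/M+\ell^de^{-M^2/2}+\ell/n)$.

By Taylor's formula in each box,
$$
F_L(J'+v)-F_L(J')\leq\kappa\sum_eb_em_e^L(J')+C\kappa^2L^dN.
$$
Since $\kappa L^d=1/L$, the inequalities (\ref{i1})--(\ref{i4}) imply $\sum_{\EE_0}X_eX_e'\leq C\delta^{1/2}N$. This sum never exceeds $4dN$, so (\ref{DC}) holds with $\lambda_1=\kappa^2/(4d)$.
\qed

The remaining case is the site overlap in zero field. Here we adapt the argument of Chatterjee \cite{ChEA} to many points and to the presence of edges that are never resampled.

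\begin{theorem}\label{ThZero}
Let $h=0$, $\delta\in(0,1)$, $r=\lceil e^M/t\rceil$ and $\lambda_1=\delta(2r+1)^{-d}$. For $n\geq r/\delta$,
$$
\e\exp\lambda_1\sum_{x\in\Lambda}\sigma_x\sigma_x'\leq\exp(C\delta\lambda_1N).
$$
\end{theorem}
\textbf{Proof.} Let $V$ consist of the sites $x$ in one residue class modulo $2r+1$ for which $x+[-r,r]^d\subseteq\Lambda$. Let $k=\lfloor r/(30\ell)\rfloor$. For $x\in V$, let $\Omega_x$ be the event that every path from $x$, stopped on reaching distance $\lfloor r/2\rfloor$, uses at least $3^{-d}k/2$ bonds of $U$. These events are independent.

To estimate $\p(\Omega_x^c)$, divide $\Z^d$ into cubes of side $10\ell$, and call a cube bad if it meets a bond outside $U$. The relevant cubes are bad with probability at most $C/M$, independently for cubes whose indices are congruent modulo $3$. A path as above visits a self-avoiding chain of $k$ adjacent cubes that starts with the cube of $x$. There are at most $(2d)^k$ chains, and each contains $k'\geq3^{-d}k$ congruent cubes. At least half of these are bad with probability at most $2^{k'}(C/M)^{k'/2}$. Hence $\p(\Omega_x^c)\leq e^{-k}$.

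Let $A\subseteq V$, and let $f$ be the Gibbs average of $\sigma_A=\prod_{x\in A}\sigma_x$. Suppose that $f_S\neq0$ and $x\in A$. Then the cluster of $x$ formed by the bonds in $S\cup(\EE\setminus U)$ reaches distance $\lfloor r/2\rfloor$. Otherwise it contains no other point of $A$, and all bonds leaving it are in $U\setminus S$. Changing the signs of their couplings preserves the conditional law, fixes $f_S$ and turns $f$ into $-f$, which forces $f_S=0$. It follows that
$$
\e\,\sigma_A\sigma_A'=\e\sum_S(1-t)^{|S|}f_S^2\leq\bigl(e^{-k}+(1-t)^{3^{-d}k/2}\bigr)^{|A|}\leq\delta^{|A|}.
$$
Expanding the exponential, we get
$$
\e\exp\delta\sum_{x\in V}\sigma_x\sigma_x'\leq(\cosh\delta+\delta\sinh\delta)^{|V|}\leq e^{2\delta^2|V|}.
$$
Now apply H\"older's inequality to the $(2r+1)^d$ residue classes. At most $C\delta N$ sites, all near the boundary, are left out.
\qed

\section{Replacement of couplings}\label{SecReplace}

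We return to two systems. In the \emph{thermal case} $\beta_1\neq\beta_2$, let $\Delta=|\beta_1-\beta_2|$. In the \emph{magnetic case} $\beta_1=\beta_2=\beta$, $h_1\neq h_2$, let $\Delta=1$. Up to and including Lemma \ref{LemChain}, whose statement is symmetric in the two systems, we number them so that $\beta_1<\beta_2$ in the first case and $h_1<h_2$ in the second.

Our first replacement gives the couplings an atom at zero. Let
$$
\nu_0=\gamma+M^{-9}\bigl(\delta_0-k_0(y)\,dy\bigr).
$$
This is a probability measure, $\nu_0\geq\gamma/2$, and $\nu_0=\gamma$ outside $[0,a]$. If $\psi\geq0$ is bounded and agrees on $[0,a]$ with a regular function, then Lemma \ref{LemKernel} and (\ref{harnack}) give
\begin{equation}
\Bigl|\int\psi\,d\nu_0-\int\psi\,d\gamma\Bigr|\leq\eta\int_0^a\psi\,d\gamma.
\label{stage1}
\end{equation}

The second replacement takes place in a block $B_z=z+[-\ell,\ell]^d$. Its \emph{interior} is $z+[-\ell+1,\ell-1]^d$, and its couplings are those on the edges that contain an interior site. In this section and the next, $J$ is a configuration of these couplings, and $\nu$ is the product of the laws $\nu_0$. We call $J$ \emph{good} if all $|J_e|\leq M$. A site $v$ is \emph{vacant} if $J_e=0$ for all $2d+1$ edges containing it. We write $J^v$ for $J$ with these couplings set to zero.

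Summing the Boltzmann factor of the block over the interior spins gives a positive function $W^j(J)$ of the boundary spins, which we normalize to have sum one. The rest of the $j$th system sees the block only through this \emph{weight}. Let $\bW(J)=(W^1(J),W^2(J))$. A \emph{test function} $\Psi(W^1,W^2)$ is a ratio of two nonzero polynomials with nonnegative coefficients, both homogeneous of degree two in $W^1$ and of degree two in $W^2$. The Gibbs average of a positive observable that does not involve the interior of the block, over at most two copies of each system, is a test function. Lower degrees are included because the weights sum to one. Note that $\Psi(\bW(J))$ is regular in each coupling.

\medskip
\noindent\textbf{Definition.} A pair of weights $\bW$ is \emph{accessible} from a good $J$ if there are a set $E$ of at most $C$ edges and a function $k$ on $[-CM,CM]^E$, with $\int k=1$ and $|k|\leq e^{CM^2}$, such that every test function satisfies
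\begin{equation}
\Bigl|\Psi(\bW)-\int k(y)\Psi\bigl(\bW(y,J_{E^c})\bigr)\,dy\Bigr|\leq\eta\,\Psi(\bW(J)).
\label{access}
\end{equation}

If $\hat J$ differs from $J$ on a bounded number of edges and its entries are bounded by $CM$, then $\bW(\hat J)$ is accessible, even with $e^{-M^4/2}$ in place of $\eta$. This follows by applying Lemma \ref{LemKernel} to one edge at a time and using (\ref{harnack}).

We also need pairs of weights that do not come from a common configuration. Let $\hat J$ differ from $J$ on at most $4d+2$ edges, with entries bounded by $2M$ in the thermal case and by $(1+1/h_2)M$ in the magnetic case. Suppose that an interior site $v$ is vacant in $\hat J$, and let $u\neq u'$ be interior neighbours of $v$. Fix a sign, and consider the constraint
\begin{equation}
\sigma_u\sigma_{u'}=\pm1\ \text{ (thermal case)},\qquad \sigma_u=\pm1\ \text{ (magnetic case)}.
\label{constraint}
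\end{equation}
For $\theta\in[0,\infty]$, define $W^j(\hat J,\theta)$ by multiplying the Boltzmann factor by $\tanh\theta$ whenever (\ref{constraint}) is violated. Thus $\theta=\infty$ gives $W^j(\hat J)$, and $\theta=0$ enforces the constraint. Flipping $\sigma_u$ shows that, for boundary spins $\omega$,
\begin{equation}
W^j(\hat J,\theta)(\omega)\ \propto\ W^j(\hat J,0)(\omega)\bigl(1+r_j(\omega)\tanh\theta\bigr),\qquad0\leq r_j\leq e^{C_1M},
\label{ratio}
\end{equation}
with some constant $C_1$. Put $\theta_*=e^{-(C_1+3)M}$. We identify the point $(\theta_1,\theta_2)$ with the pair $(W^1(\hat J,\theta_1),W^2(\hat J,\theta_2))$.

Some points are realized by actual couplings. Let $\vartheta(x)=-\frac12\log\tanh x=\mathrm{artanh}\,e^{-2x}$. Put a coupling $x>0$ on $\{v,u\}$, and a coupling $\pm y$, $y>0$, on $\{v,u'\}$ in the thermal case or on $\{v\}$ in the magnetic case. Summing over $\sigma_v$ produces the point with coordinates
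\begin{equation}
\theta_j=\vartheta(\beta_jx)+\vartheta(\beta_jy)\quad\text{ or }\quad\theta_j=\vartheta(\beta x)+\vartheta(\beta h_jy),
\label{series}
\end{equation}
respectively. We call it \emph{physical} if $x,y\leq CM$, with $C$ large enough for Lemma \ref{LemRegion} below. Physical points are accessible. The next lemma extrapolates from them to the hard constraint.

\begin{lemma}\label{LemRay}
Let $\theta_1,\theta_2\leq\theta_*$. If $(\tau\theta_1,\tau\theta_2)$ is physical for all $\tau\in[1,6/5]$, then it is accessible, with $\eta/2$ in place of $\eta$, for all $\tau\in[0,6/5]$. The same holds for the points $(\infty,\tau\theta_2)$.
\end{lemma}
\textbf{Proof.} Let $\psi(\tau)$ be the value of a test function at this point. By (\ref{ratio}), for complex $|\tau|\leq e^{2M}$ its numerator and denominator are $1+O(e^{-M})$ times their values at $\tau=0$. So $\psi$ is analytic in this disc and, by (\ref{ratio}) and (\ref{harnack}), bounded by $e^{CM}\Psi(\bW(J))$. On $[0,6/5]$, its Taylor polynomial of degree $m=M^2$ has error at most $e^{CM^2-2M^3}\Psi(\bW(J))$.

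Use Lagrange interpolation at the nodes $1+i/(5m)$, $0\leq i\leq m$. For $\tau\in[0,6/5]$, the absolute values of the coefficients add up to at most
$$
\sum_{i\leq m}\frac{(6/5)^m(5m)^m}{i!\,(m-i)!}\leq(12e)^m.
$$
The nodes are physical. The corresponding combination of their kernels satisfies (\ref{access}) with relative error $e^{CM^2}(e^{-2M^3}+e^{-M^4/2})\leq\eta/2$.
\qed

The difference between the two systems enters through the following fact: the physical points fill a region with interior.

\begin{lemma}\label{LemRegion}
Exclude the magnetic case with $h_1=0$. There are functions $g_-\leq g_+$ on $[\theta_*,\infty)$ and numbers $0<s_-<s_+\leq1$ such that
\begin{itemize}
\item[(a)] every point $(\theta,\theta')$ with $g_-(\theta)\leq\theta'\leq g_+(\theta)$ is physical;
\item[(b)] $g_-$ is increasing and $1$-Lipschitz, and $g_+-g_-$ is nondecreasing;
\item[(c)] $g_-(\theta)\leq s_-\theta$ and $s_+\theta\leq g_+(\theta)$ on $[\theta_*,6\theta_*/5]$, and $s_+-s_-\geq\Delta e^{-CM}$.
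\end{itemize}
\end{lemma}
\textbf{Proof.} In the thermal case, define $g$ by $g(\vartheta(\beta_1x))=\vartheta(\beta_2x)$. At $\theta=\vartheta(\beta_1x)$,
$$
g'(\theta)=\frac{\beta_2\sinh2\beta_1x}{\beta_1\sinh2\beta_2x},\qquad
\frac{\theta g'(\theta)}{g(\theta)}=\frac{\beta_2\phi(e^{-2\beta_2x})}{\beta_1\phi(e^{-2\beta_1x})},
$$
where $\phi(w)=w/((1-w^2)\,\mathrm{artanh}\,w)=1+O(w^2)$. The first expression lies in $(0,1)$ and decreases in $x$, so $g$ is convex, increasing and $1$-Lipschitz. The $\beta$-derivative of $\log(\beta\phi(e^{-2\beta x}))$ is $1/\beta+O(xe^{-4\beta x})$. So the second expression shows that $s(\theta)=g(\theta)/\theta$ satisfies
\begin{equation}
c\Delta\leq\theta s'(\theta)/s(\theta)\leq C\Delta\quad\text{ for }\theta\leq c.
\label{slope}
\end{equation}
Let $b=\theta_*/k$ for a large constant $k\geq20$, and set
$$
g_-(\theta)=2g(\theta/2),\quad g_+(\theta)=g(\theta-b)+g(b),\quad s_-=s(0.6\,\theta_*),\quad s_+=s(0.9\,\theta_*).
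$$
By (\ref{series}), the points $(\theta,g(\theta-b')+g(b'))$ with $b\leq b'\leq\theta/2$ are physical, which gives (a). Convexity gives (b). The first inequality in (c) holds because $s$ increases. The last one follows from (\ref{slope}) and $s_-\geq e^{-CM}$. For the second, note that $g_+(\theta)/\theta$ is a weighted mean of $s(\theta-b)$ and $s(b)$, with weight at most $1/k$ on $s(b)$. By the concavity of the logarithm and (\ref{slope}),
$$
\log\frac{g_+(\theta)}{s_+\theta}\geq\Delta\Bigl(\frac c2\log\frac{19}{18}-\frac{C\log k}k\Bigr)\geq0.
$$

In the magnetic case, define $g$ in the same way with $\beta h_1<\beta h_2$ in place of $\beta_1<\beta_2$. Then $g(\theta)=o(\theta)$ as $\theta\to0$. With $b=\theta_*/10$, the points $(\theta,g(\theta-b')+b')$ with $b\leq b'\leq\theta-b$ are physical. Take $g_-(\theta)=g(\theta-b)+b$, $g_+(\theta)=g(b)+\theta-b$, $s_-=1/3$ and $s_+=2/3$.
\qed

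\section{Motion of vacancies}\label{SecMotion}

A \emph{chain} is a sequence of pairs of weights, all accessible from $J$, in which any two consecutive pairs have the same first coordinate or the same second coordinate.

\begin{lemma}\label{LemStair}
There is a chain of length at most $e^{CM}/\Delta$ from $\bW(\hat J)$ to a pair with second coordinate $W^2(\hat J,0)$.
\end{lemma}
\textbf{Proof.} In the magnetic case with $h_1=0$, the points $(\infty,\theta)$ with $\theta\in[\theta_*,6\theta_*/5]$ are physical. By Lemma \ref{LemRay}, the points $(\infty,\infty)$ and $(\infty,0)$ form a chain.

In the other cases, let $\xi(\theta)=s_-\theta$ for $\theta\leq6\theta_*/5$, and extend $\xi$ continuously to larger $\theta$ as $g_-$ plus a constant. It is increasing and $1$-Lipschitz. Let $w(\theta)=(s_+-s_-)\min(\theta,\theta_*)$. By Lemmas \ref{LemRay} and \ref{LemRegion}, all points $(\theta,\theta')$ with $\xi(\theta)\leq\theta'\leq\xi(\theta)+w(\theta)$ are accessible.

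Start from $x_0=e^{-M^4}$, put $x_{i+1}=x_i+w(x_i)$, and stop at the first $k$ with $x_k\geq M^4$. Then $k\leq e^{CM}/\Delta$, and the points
$$
\ldots,\ (x_i,\xi(x_i)),\ (x_i,\xi(x_{i+1})),\ (x_{i+1},\xi(x_{i+1})),\ \ldots
$$
form a chain. Add $(x_0,0)$ at its beginning, and $(x_k,\infty)$, $(\infty,\infty)$ at its end. By (\ref{ratio}), the values of a test function at $(x_0,0)$ and $(x_k,\infty)$ differ from those at $(0,0)$ and $(\infty,\infty)$ by at most $e^{CM-M^4}\Psi(\bW(J))$. So the added points are accessible. Now reverse the order.
\qed

Next we transport a vacancy to the centre of the block, restoring the couplings behind it. This use of a mobile defect is modelled on path arguments for kinetically constrained spin models \cite{CMRT}.

\begin{lemma}\label{LemChain}
If $J$ is good and has a vacant site within distance $\ell-3$ of $z$, then there is a chain of length at most $e^{CM}/\Delta$ from $\bW(J)$ to $\bW(J^z)$.
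\end{lemma}
\textbf{Proof.} It is enough to join $\bW(J^v)$ to $\bW((J^v)^u)$ for any neighbours $v,u$ within distance $\ell-3$ of $z$. Exchanging their roles then joins $\bW(J^v)$ to $\bW(J^u)$. We repeat this along a shortest path from the vacant site, where $J^v=J$, to $z$.

By Lemma \ref{LemStair}, two configurations in which $v$ is vacant can be joined whenever they give the second system the same weight under the constraint (\ref{constraint}).

Consider the thermal case. Let $u'$ be a neighbour of $v$ in a direction perpendicular to $u-v$, and let $w=u+u'-v$. Denote by $(x,y)$ the couplings on $\{u,w\}$ and $\{u',w\}$. Under the constraint $\sigma_u\sigma_{u'}=\pm1$, the weight depends on them only through $x\pm y$. Using first the plus sign and then the minus sign, we can make the moves
$$
(x,y)\to(x/2,\,y+x/2)\to(0,y).
$$
This removes, one after another, the $2d-2$ bonds at $u$ perpendicular to $u-v$. The same moves, applied to the couplings on $\{u\}$ and $\{u'\}$, remove the field at $u$. Only the bond $\{u,2u-v\}$ is left at $u$. Summing over $\sigma_u$ now gives a constant, so this bond can be removed without changing either weight.

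In the magnetic case, let $w\neq v$ be a neighbour of $u$, and let $(x,y)$ be the couplings on $\{u,w\}$ and $\{w\}$. Under the constraint $\sigma_u=\pm1$, the second weight depends on them only through $\pm x+h_2y$. We make the moves $(x,y)\to(x/2,\,y+x/(2h_2))\to(0,y)$ for each $w$. After this the field at $u$ affects neither weight.
\qed

We now put these chains into the law of the block. We say that $J'$ is obtained from $J\sim\nu$ by \emph{$\eps$-noise at $z$} if, when $J$ is good, with probability $\eps$ all the couplings at $z$ are resampled from $\nu_0$ conditioned on $[-M,M]$. In all other cases $J'=J$.

\begin{theorem}\label{ThBlock}
There are $\eps\geq\Delta^2e^{-CM^2}$ and a probability measure $\mu$ on pairs of weights, with marginals $\mu_1,\mu_2$, such that the following hold.
\begin{itemize}
\item[(a)] For every test function, $\bigl|\int\Psi\,d\mu-\int\Psi(\bW(J))\,d\nu\bigr|\leq\eta\int\Psi(\bW(J))\,d\nu$.
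\item[(b)] $\mu_1$ is the average of the law of $W^1(J)$ under $\nu$ and a probability measure $\mu'$.
\item[(c)] Let $(W,W')$ be equal to $(W^1(J),W^1(J'))$ with probability $1/2$, where $J'$ is obtained by $\eps$-noise at $z$. Otherwise let $W=W'\sim\mu'$. Then, for $f_j\in L^2(\mu_j)$,
\begin{equation}
\Bigl(\int f_1(W^1)f_2(W^2)\,d\mu\Bigr)^2\leq\e f_1(W)f_1(W')\int f_2^2\,d\mu_2.
\label{maxcorr}
\end{equation}
\end{itemize}
The same is true with the two systems exchanged.
\end{theorem}
\textbf{Proof.} For $J$ as in Lemma \ref{LemChain}, let $\bW_1(J),\ldots,\bW_k(J)$ be the chain constructed there. We repeat the last term so that the length $k\leq e^{CM}/\Delta$ does not depend on $J$. Let $K_i(J,\cdot)$ be the signed measure on configurations that represents $\bW_i(J)$ in (\ref{access}). For the other good $J$, use the sequence $\bW(J)$, $(W^1(J),W^2(J^z))$, $\bW(J^z)$, extended in the same way, and let $K_i(J,\cdot)=\delta_J$. All these choices can be made measurably.

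There are at most $\ell^C$ possible sets $E$, and $\nu_0\geq\gamma/2$. Therefore the signed measure $\bar K=k^{-1}\sum_i\int_{\rm good}K_i(J,\cdot)\,d\nu(J)$ satisfies $|\bar K|\leq e^{CM^2}\nu$. Choose $p_*\in[e^{-CM^2},1/2]$ with $p_*|\bar K|\leq\nu/2$, and define
$$
\mu=(\nu-p_*\bar K)\circ\bW^{-1}+\frac{p_*}k\sum_{i\leq k}\int_{\rm good}\delta_{\bW_i(J)}\,d\nu(J).
$$
This is a probability measure, and (b) holds.

In (a), the configurations covered by Lemma \ref{LemChain} contribute a relative error of at most $\eta/2$, by (\ref{access}). For the others, $\Psi(\bW_i(J))\leq e^{CM}\Psi(\bW(J))$. Consider the probability measure proportional to $\Psi(\bW(J))\,d\nu$. By (\ref{harnack}), a site is vacant with conditional probability at least $cM^{-9(2d+1)}$, given the couplings not containing it. There are $c\ell^d$ pairwise nonadjacent sites within distance $\ell-3$ of $z$. By (\ref{params}), none of them is vacant with probability at most $e^{-M^4}$. This proves (a).

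For (c), let $\tilde f(J)=f_1(W^1(J))$, and let $d_i$ be the value of $f_1(W^1)-f_2(W^2)$ at $\bW_i(J)$. At each step of the sequence, $f_1$ either stays the same or changes by $d_{i+1}-d_i$. Hence $(\tilde f(J)-\tilde f(J^z))^2\leq4k\sum_id_i^2$. Let $\e_z$ average over the couplings at $z$ within the good set. Since $\tilde f(J^z)$ does not depend on these couplings,
$$
\int(f_1-f_2)^2\,d\mu\geq\frac{p_*}{4k^2}\int_{\rm good}(\tilde f-\e_z\tilde f)^2\,d\nu.
$$
With $\eps=p_*/(2k^2)$, the right side equals $\int f_1^2\,d\mu_1-\e f_1(W)f_1(W')$. Thus
$$
2\int f_1f_2\,d\mu\leq\e f_1(W)f_1(W')+\int f_2^2\,d\mu_2,
$$
and optimizing over multiples of $f_2$ gives (\ref{maxcorr}).
\qed

\section{Comparison with chaos in disorder}\label{SecCompare}

Inequality (\ref{maxcorr}) tensorizes, as bounds on maximal correlation do \cite{Wit}. Indeed, let $T:L^2(\mu_1)\to L^2(\mu_2)$ be the conditional expectation under $\mu$, and let $S$ be the self-adjoint Markov operator of the pair $(W,W')$. Then (\ref{maxcorr}) says that $0\leq T^*T\leq S$, and this order is preserved by tensor products. So (\ref{maxcorr}) holds for functions of several independent blocks. Summing over coordinates, we see that it also holds for functions with values in a Hilbert space.

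Let $X_e,X_e'$ be defined by (\ref{Xs}) for the first system. Let $Y_e=\pm\rho_e$, or let $(Y_e)$ be a simple family of functions of $J$.

\begin{theorem}\label{ThCompare}
There is a constant $C_*$ such that, with $t=\Delta^2e^{-C_*M^2}$, for all $n$ and $0<\lambda\leq\lambda_1$,
$$
\e\Bigl\la\exp\lambda\sum_{e\in\EE_0}X_eY_e\Bigr\ra
\leq2\exp\Bigl[CN\Bigl(\frac{\lambda^2}{\lambda_1}+\frac{\lambda_1}M+\eta\Bigr)\Bigr]
\Bigl(\e\exp\lambda_1\sum_{e\in\EE_0}X_eX_e'\Bigr)^{1/2}.
$$
The last expectation refers to the perturbation of Section \ref{SecDisorder}. The same is true with the two systems exchanged.
\end{theorem}
\textbf{Proof.} \emph{Step 1.} Simple families do not change while a coupling varies in $[0,a]$. So we can use (\ref{stage1}) to replace $\gamma$ by $\nu_0$ on one edge of $\EE$ at a time, as in Lindeberg's method. This costs a factor $e^{C\eta N}$.

Independently, declare each site \emph{frozen} with probability $p$, \emph{noisy} with probability $p$, and neither otherwise. A frozen or noisy site is \emph{marked}. A marked site $z$, and its block, are \emph{active} if $B_z\subseteq\Lambda$ and no other marked site is within distance $2\ell$ of $z$. Active blocks are disjoint. Let $A$ be the set of edges of $\EE_0$ at distance more than $2\ell$ from all marked sites, and define $A'\supseteq A$ in the same way with frozen sites. By Markov's inequality, the event $\Omega=\{|\EE_0\setminus A|\leq CN/M\}$ has probability at least $1/2$. The left side in the theorem is therefore at most
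$$
2e^{CN(\eta+\lambda/M)}\,\e\, I_\Omega\Bigl\la\exp\lambda\sum_{e\in A}X_eY_e\Bigr\ra.
$$

\emph{Step 2.} Condition on the set of marked sites and on the couplings outside the active blocks. The observable involves neither the interior spins nor the couplings of these blocks, so its Gibbs average is a test function in each of them. By Theorem \ref{ThBlock}(a), we can give their pairs of weights independent laws $\mu$, at the cost of another factor $e^{C\eta N}$.

For $x\in\mathbb{R}^A$, let $\mathrm{Exp}(x)=\bigoplus_{k\geq0}x^{\otimes k}/\sqrt{k!}$, so that $\mathrm{Exp}(x)\cdot\mathrm{Exp}(y)=e^{x\cdot y}$. The Gibbs average equals $f_1\cdot f_2$, where
$$
f_1=\bigl\la\mathrm{Exp}(\lambda_1^{1/2}X_A)\bigr\ra,\qquad f_2=\bigl\la\mathrm{Exp}(\lambda\lambda_1^{-1/2}Y_A)\bigr\ra.
$$
Here $f_j$ depends only on the weights of the $j$th system, and $|f_2|^2\leq e^{CN\lambda^2/\lambda_1}$. Apply the tensorized form of (\ref{maxcorr}), and then Jensen's inequality to the conditioning. Apart from factors allowed by the theorem, we are left with the square root of
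\begin{equation}
\e\, I_\Omega\exp\lambda_1\sum_{e\in A}X_eX_e',
\label{pairmodel}
\end{equation}
computed for two copies of the first system. The type of a marked site serves as the fair coin in Theorem \ref{ThBlock}(c). Thus the copies share a weight with law $\mu'$ in each active frozen block. Everywhere else they have couplings with law $\nu_0$, and they differ by $\eps$-noise at the active noisy sites. We restore the interior spins of the noisy blocks. At the cost of $e^{CN\lambda_1/M}$, we can then replace $A$ by $A'$ in (\ref{pairmodel}), and $\Omega$ by $\Omega'=\{|\EE_0\setminus A'|\leq CN/M\}$.

\emph{Step 3.} Condition on the frozen sites, the marks within distance $2\ell$ of them, the weights of the active frozen blocks, the couplings outside $\EE$, and the positions and values of the couplings exceeding $M$ in absolute value. This determines the set $U$ of Section \ref{SecDisorder}, which does not depend on the couplings in the frozen blocks. The remaining couplings are independent, and $f=\la\mathrm{Exp}(\lambda_1^{1/2}X_{A'})\ra$ is a function of them alone. If $f=\sum_Sf_S$ is its Efron--Stein decomposition, then, conditionally,
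$$
\e f(J)\cdot f(J')=\sum_S\|f_S\|^2\,\e(1-\eps)^{n(S)},
$$
where $n(S)$ is the number of active noisy sites that have a good block and belong to an edge of $S$.

Among the sites of the edges in $S\cap U$, we can choose at least $c\ell^{-d}|S\cap U|$ at mutual distances greater than $4\ell$. By the definition of $U$, their blocks are good and contained in $\Lambda$, and the marks within distance $2\ell$ of them have not been exposed. So they are active and noisy independently, each with probability at least $p/2$. For $C_*$ large,
$$
\e(1-\eps)^{n(S)}\leq(1-\eps p/2)^{c\ell^{-d}|S\cap U|}\leq(1-t)^{|S\cap U|}.
$$
Hence our expectation can only increase if the noise in the blocks is replaced by independent resampling of the edges of $U$ with probability $t$.

\emph{Step 4.} It remains to undo the replacements. As a function of the common weight of a frozen block, the Gibbs average over the two copies is a test function. By Theorem \ref{ThBlock}(a) and (b), its mean under $\mu'$ is at most $1+2\eta$ times its mean under the law of $W^1(J)$. So we can give the frozen blocks ordinary couplings again. We then replace $A'$ by $\EE_0$ and drop $I_{\Omega'}$. Finally, we condition on the set of couplings exceeding $M$ in absolute value and use (\ref{stage1}) to replace $\nu_0$ by $\gamma$. This is done once for each shared coupling and twice for each resampled one. The total cost is $e^{CN(\eta+\lambda_1/M)}$, and the resulting pair of systems is the one in Section \ref{SecDisorder}.
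\qed

\section{Concentration of the overlaps}

\textbf{Proof of Theorem \ref{Th1}.} Let $\EE_0$ be the set of sites or the set of bonds, and fix $\delta\in(0,1)$. Choose simple translation covariant families $\varphi^j$ with $\|\varphi_e^j-m_e^j\|\leq\delta$, taking $\varphi_x^j=0$ on sites if $h_j=0$. Let $t$ be as in Theorem \ref{ThCompare}. Since $\Delta$ is fixed, $t\geq e^{-CM^2}$ for large $M$. By Theorem \ref{ThField} or Theorem \ref{ThZero}, each system satisfies (\ref{DC}) with some $\lambda_1\geq e^{-CM^2}$.

Fix $M$ so large that $1/M\leq\delta^{1/2}$ and $\eta=e^{-M^3}\leq\delta^{1/2}\lambda_1$. Take $\lambda=\delta^{1/4}\lambda_1$ in Theorem \ref{ThCompare}. Its right side is at most $C\exp(C_2\delta^{1/4}\lambda N)$ for some constant $C_2$. Markov's inequality, applied with both signs of $Y$, gives
\begin{equation}
\e\Bigl\la I\Bigl(\Bigl|\sum_{e\in\EE_0}X_eY_e\Bigr|\geq(C_2+1)\delta^{1/4}N\Bigr)\Bigr\ra\leq C\exp\bigl(-\delta^{1/2}\lambda_1N\bigr).
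\label{final}
\end{equation}
Now write
$$
\sigma_e\rho_e=(\sigma_e-\varphi_e^1)\rho_e+(\rho_e-\varphi_e^2)\varphi_e^1+\varphi_e^1\varphi_e^2.
$$
The first two terms are controlled by (\ref{final}), the second with the systems exchanged. The last terms are bounded and have finite range of dependence. So their average over $\EE_0$ is within $\delta$ of its mean, except with probability exponentially small in $N$. For large $n$ this mean is within $3\delta$ of the corresponding constant in (\ref{chis}). Choosing $\delta$ small in terms of $q$ proves (\ref{main}). If $h_1=0$ or $h_2=0$ then $\chi=0$ by Lemma \ref{LemLocal}.
\qed

\noindent
\textbf{Proof of Theorem \ref{Th2}.} By (\ref{main}), Markov's inequality and the Borel--Cantelli lemma, the following holds almost surely. For each rational $q>0$, the event in (\ref{main}) has $G^1\times G^2$-probability at most $e^{-cN/2}$ for all large $n$, where $c=c(q)$. Almost surely we also have $\sum_{f\in\partial_e\Lambda}|J_f|=o(N)$. The marginal on $\Lambda$ of any Gibbs measure $\Gamma^j$ is a mixture of measures with fixed boundary spins, so it is bounded by
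$$
\exp\Bigl(2\beta_j\sum_{f\in\partial_e\Lambda}|J_f|\Bigr)\,G^j=e^{o(N)}G^j.
$$
The $\Gamma^1\times\Gamma^2$-probabilities of the same events are therefore summable in $n$, and we apply the Borel--Cantelli lemma again.
\qed

\noindent
\textbf{Proof of Theorem \ref{Th3}.} We may assume that $\Delta>0$. Take $\varphi=0$, $Y_x=\pm\rho_x$, and $\delta$ with $(C_2+1)\delta^{1/4}\leq q$. Only Theorems \ref{ThZero} and \ref{ThCompare} are needed, and their constants are uniform over the interval of temperatures. Let $M$ be the smallest integer that exceeds a large constant $M_0(\delta)$ and satisfies $M^{5/2}\geq\log(1/\Delta)$. Then
$$
\lambda_1=\delta(2r+1)^{-d}\geq\delta\Delta^{2d}e^{-CM^2},
$$
so $\eta\leq\delta^{1/2}\lambda_1$, and $\lambda_1\geq c'\Delta^{2d+\alpha}$ with $c'>0$ depending also on $q$ and $\alpha$. For $n\geq r/\delta$, the derivation of (\ref{final}) gives
$$
\e\bigl\la I(|R|\geq q)\bigr\ra\leq4\exp\bigl(-\delta^{1/2}\lambda_1N\bigr).
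$$
For $n<r/\delta$, the quantity $\lambda_1N$ is bounded in terms of $\delta$, and the claimed bound exceeds $1$ once $c$ is small enough.
\qed

\end{document}
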